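\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\inter}{int}

\title{Non-Hopfian aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed aspherical four-manifolds with prescribed self-homotopy equivalences, as level sets in five-manifolds obtained by reflections. As an application we answer Hopf's problem for aspherical manifolds in the negative. More precisely, we show that in every dimension $n\geq4$
\begin{itemize}
\item[(1)] there is a closed, smooth, aspherical manifold with a self-map of degree one which is not injective on the fundamental group;
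\item[(2)] there are two closed, smooth, aspherical manifolds which map to each other with degree one, although their fundamental groups are not commensurable.
\end{itemize}
Neither phenomenon occurs in lower dimensions.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

A classical problem attributed to Hopf asks whether a self-map of degree one of a closed oriented manifold must be a homotopy equivalence~\cite[Problem 5.26]{Kirby}. It is a basic question about the domination relation, which compares manifolds by the existence of maps of non-zero degree. Neofytidis~\cite{Neo14} studied this relation, and the degrees of self-maps, for simply connected manifolds. For those, Whitehead's theorem answers Hopf's problem affirmatively. At the other extreme are the aspherical manifolds, for which the problem concerns the fundamental group alone.

Recall that a group is called Hopfian if all its surjective endomorphisms are injective. Maps of degree one are $\pi_1$-surjective, so Hopf's problem has an affirmative answer for every aspherical manifold with Hopfian fundamental group. Finitely generated residually finite groups are Hopfian by a theorem of Mal'cev. This covers all closed manifolds of dimension at most three, by~\cite{Hempel} and geometrization. Torsion-free hyperbolic groups are Hopfian by work of Sela~\cite{Sela}, and so are the fundamental groups of circle bundles over closed aspherical manifolds with hyperbolic fundamental groups~\cite{Neo23}. For results which do not assume asphericity, see Hausmann~\cite{Haus}.

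Mess~\cite{Mess} found closed aspherical manifolds whose fundamental groups are not residually finite. Whether the fundamental group of a closed aspherical manifold is always Hopfian has remained a long-standing question; cf.~\cite{Neo23}. Neofytidis also posed a strong version of Hopf's problem: is every self-map of non-zero degree of a closed oriented aspherical manifold either a homotopy equivalence or homotopic to a covering? See~\cite[Problem 1.2]{Neo23} and~\cite[Problem 3.4]{Neo26}.

Our main result answers both questions.

\begin{thm}\label{t:main}
For every $n\geq4$ there is a closed, oriented, smooth, aspherical $n$-manifold $M$ with a map $f\colon M\longrightarrow M$ of degree one which is not $\pi_1$-injective. In particular, $f$ is not a homotopy equivalence and $\pi_1(M)$ is not Hopfian.
\end{thm}

By the results above, the bound on the dimension is optimal. Our method shows moreover that domination is not antisymmetric on aspherical manifolds, even if one allows only maps of degree one and identifies manifolds with homotopy equivalent finite covers.

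\begin{thm}\label{t:order}
For every $n\geq4$ there are closed, oriented, smooth, aspherical $n$-manifolds $M_1$ and $M_2$ with maps $M_1\longrightarrow M_2$ and $M_2\longrightarrow M_1$ of degree one, such that no finite index subgroup of $\pi_1(M_1)$ is isomorphic to a finite index subgroup of $\pi_1(M_2)$.
\end{thm}

The usual way to transfer a property of a finite aspherical complex to a closed aspherical manifold is Davis's reflection group trick~\cite{Davis,DavisBook}. It depends on a triangulation of the boundary of a thickening, and so it does not in general transfer self-maps. We get around this by reflecting in one dimension higher. We arrange that the resulting five-manifold has an infinite cyclic cover which deformation retracts onto a closed four-manifold. The deck transformation then supplies the self-map. The precise statement is the following.

\begin{thm}\label{t:construction}
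Let $K$ be a compact, connected, aspherical, two-dimensional polyhedron in the interior of an oriented PL four-manifold. Let $\wh K\longrightarrow K$ be a connected infinite cyclic covering and $\delta$ a generator of its deck group. Let $K_0\subset K$ be a compact subpolyhedron over which the covering is trivial, and let $V$ be a regular neighborhood of $K_0$.

Then there are a closed, connected, oriented PL four-manifold $F$ containing $V$, a homotopy equivalence $\tau\colon F\longrightarrow F$ of degree one, and a map $i\colon\wh K\longrightarrow F$ with the following properties.
\begin{enumerate}
\item $\tau\circ i$ is homotopic to $i\circ\delta$.
\item On some lift of $K_0$, the map $i$ is the inclusion $K_0\subset V\subset F$.
\item If $A$ is a connected aspherical CW complex containing $\wh K$ as a subcomplex, then $F\cup_iA$ is aspherical and $A\longrightarrow F\cup_iA$ is $\pi_1$-injective.
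\item For $A$ as in {\rm(3)}, suppose that $x,y\in\pi_1(F\cup_iA)$ satisfy $yx^my^{-1}=x^l$, where $x$ has infinite order, $ml\neq0$ and $|m|\neq|l|$. Then $\langle x,y\rangle$ embeds in $\pi_1(A)$ or in $\pi_1(\wh K)$.
\end{enumerate}
\end{thm}

For Theorem~\ref{t:main} we take $\wh K$ to be a chain of copies of the presentation complex of Baumslag's group~\cite{Baumslag}. It contains loops $a_k$, $k\in\Z$, which are shifted by $\delta$, such that killing $a_0$ kills $a_1$ but not $a_{-1}$. We kill $a_0$ in $F$ by replacing $V$ with a homotopy circle. The new manifold is aspherical, and $\tau$ induces a self-map of it which kills $a_{-1}$. Property (4) is needed only for Theorem~\ref{t:order}.

Several of the ideas we use have precedents. Changing a space at selected levels of an infinite cyclic cover is the idea behind Leary's generalization~\cite{Leary} of the Bestvina--Brady groups~\cite{BB}. Davis~\cite{Davis98} and Leary combined such groups with reflections to obtain Poincar\'e duality groups which are not finitely presented. Circle-valued maps on spaces built by reflections were studied by Jankiewicz, Norin and Wise~\cite{JNW}, and our five-manifolds are modeled on the flip graph manifolds of dimension three. Relations in which the death of one generator forces that of the next go back to Higman~\cite{Higman}; see also Baumslag and Miller~\cite{BM}. The replacement of $V$ is the exchange of a dot and a zero known from corks. Such exchanges were combined with reflections in~\cite{DHHRS}.

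\subsection*{Outline}
In Section~\ref{s:construction} we prove Theorem~\ref{t:construction}. We apply it in Sections~\ref{s:self} and~\ref{s:order} to prove Theorems~\ref{t:main} and~\ref{t:order} respectively. In Section~\ref{s:final} we treat other degrees and mention two questions. We use standard PL topology as in~\cite{RS}, and the fact that PL four-manifolds are smoothable.

\section{Construction of aspherical four-manifolds}\label{s:construction}

We first prove a version of the reflection group trick which allows us to change a single chamber in a covering space. We then build a five-dimensional chamber out of products with intervals. After reflection these intervals become circles, and $F$ will be a level set of a circle-valued map which increases along all of them.

We repeatedly use the following gluing principle. A map between two finite unions of subcomplexes is a homotopy equivalence if it restricts to homotopy equivalences between corresponding members and between all their corresponding intersections; see~\cite[Section 4.G]{Hatcher}, also for the nerve lemma.

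\subsection{Reflections}

Let $C$ be a compact connected polyhedron with a finite family $(C_s)_{s\in S}$ of compact subpolyhedra, called \emph{mirrors}. For $J\subset S$ put $C_J=\bigcap_{s\in J}C_s$, and let $W_J=(\Z/2)^J$, written multiplicatively with generating set $J$. Define
\[
U(C,S)=(W_S\times C)/\sim,\qquad(\gamma,x)\sim(\gamma s,x)\ \text{ for }x\in C_s.
\]
This space is a union of copies $\gamma C$ of $C$, the \emph{chambers}. We call the family of mirrors \emph{flag} if every mirror is non-empty and $C_J$ is contractible whenever $J\neq\emptyset$ and the mirrors $C_s$, $s\in J$, meet pairwise. Contractible spaces are understood to be non-empty.

\begin{lem}\label{l:reflection}
Suppose that $C$ is aspherical and its family of mirrors is flag. Let $\wh U\longrightarrow U(C,S)$ be a connected covering, $\wh C$ a component of the preimage of $C$, and $C^+$ a connected aspherical CW complex containing $\wh C$ as a subcomplex. Put $X=\wh U\cup_{\wh C}C^+$. Call $C^+$, and the components other than $\wh C$ of the preimages of the chambers, the pieces of $X$.

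Then $X$ is aspherical and all its pieces are $\pi_1$-injective. If $x,y\in\pi_1(X)$ satisfy $yx^my^{-1}=x^l$, where $x$ has infinite order, $ml\neq0$ and $|m|\neq|l|$, then $\langle x,y\rangle$ is conjugate into the fundamental group of a piece.
\end{lem}

\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being trivial. Let $U^c=U(\Cone(C),S)$, with the same mirrors. Since the cone is contractible, the covering projection extends to a map $X\longrightarrow U^c$.

Let $s\in S$, and let $J\subset S\setminus\{s\}$ consist of indices of mirrors which meet $C_s$. We call a translate of $W_JC_s$ a \emph{wall}. It is a copy of $U(C_s,J)$, formed with the flag family $(C_s\cap C_j)_{j\in J}$. Hence it is connected and, by induction, aspherical.

We claim that every wall is a retract of $U^c$. For each non-empty $J'\subset J$ with $C_{J'}\neq\emptyset$, the space $C_{J'}\cap C_s$ is contractible. By downward induction on $J'$, we can therefore extend the identity of $C_s$ to a map $r\colon\Cone(C)\longrightarrow C_s$ with $r(C_{J'})\subset C_{J'}\cap C_s$ for all such $J'$. Then $[\gamma,x]\mapsto[\gamma_J,r(x)]$ is a retraction onto $W_JC_s$, where $\gamma_J$ is the projection of $\gamma$ to $W_J$. It follows that each component of the preimage of a wall in $\wh U$ is aspherical and that its fundamental group injects into $\pi_1(U^c)$. In particular, it is $\pi_1$-injective in every subspace of $X$ containing it.

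Write $S=\{s_1,\dots,s_N\}$ and $S_k=\{s_1,\dots,s_k\}$. Let $X(\gamma,k)$ be the union of the pieces lying over the chambers $\gamma\gamma'C$ with $\gamma'\in W_{S_k}$. Then
\begin{equation}\label{eq:splitting}
X(\gamma,k)=X(\gamma,k-1)\cup X(\gamma s_k,k-1).
\end{equation}
The two terms intersect in the preimage of $\gamma W_{S_{k-1}}C_{s_k}$, which is a disjoint union of walls. A graph of aspherical spaces with $\pi_1$-injective aspherical edge spaces is aspherical, and its vertex spaces are $\pi_1$-injective~\cite{SW}. Applying this to \eqref{eq:splitting} for $k=1,\dots,N$ proves the first assertion.

For the second, let $\mathcal W$ be the right-angled Coxeter group on $S$ in which two generators commute exactly when their mirrors meet. By~\cite[Chapter 9]{DavisBook}, $\pi_1(U^c)$ is the kernel of $\mathcal W\longrightarrow W_S$. This group acts freely, properly and cocompactly on a CAT(0) complex~\cite[Chapter 12]{DavisBook}. Comparing translation lengths, we see that $x$ maps trivially to $\pi_1(U^c)$.

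Now consider the Bass--Serre tree of \eqref{eq:splitting} for $k=N$. Again by translation lengths, $x$ fixes a vertex. No non-trivial power of $x$ fixes an edge, because edge groups inject into $\pi_1(U^c)$. Thus this vertex is the only fixed point of $x^m$ and of $x^l$, and so it is fixed by $y$. Repeating the argument for $k=N-1,\dots,1$, we arrive at a piece.
\end{proof}

\subsection{The chamber}

We now take up the data of Theorem~\ref{t:construction}. Triangulate the ambient four-manifold so that $K_0$ and $K$ are subcomplexes. After a barycentric subdivision, both are full subcomplexes and $K$ is a flag complex. In particular, $K$ does not contain four pairwise adjacent vertices. We write $u,v,w$ for vertices, $e$ for edges, $\sigma$ for triangles and $\rho$ for arbitrary simplices, always of $K$.

Let $D_\rho$ be the dual cell of $\rho$ in the ambient manifold. It is a ball of dimension $4-\dim\rho$. By fullness, cells $D_v$ have a common point only if their vertices span a simplex $\rho$ of $K$, and then their intersection is $D_\rho$. The union $Q=\bigcup_{v\in K}D_v$ is a regular neighborhood of $K$, and we may take $V=\bigcup_{v\in K_0}D_v$.

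For every vertex $v$, let $I_v$ be a copy of $[-1,1]$ with coordinate $t_v$. We shall define contractible \emph{blocks}
\[
B_\rho=P_\rho\times\prod_{v\in\rho}I_v,\qquad\dim P_\rho=4-2\dim\rho,
\]
compatible PL functions $h\colon B_\rho\longrightarrow\R$, and compatible PL homeomorphisms from $D_\rho$ onto the zero set $Z_\rho\subset B_\rho$ of $h$.

\smallskip
\emph{Triangles.} For $\sigma=uvw$, let $P_\sigma$ be a point and $h=t_u+t_v+t_w$. Then $Z_\sigma$ is a hexagon. Choose any PL homeomorphism $D_\sigma\cong Z_\sigma$.

\smallskip
\emph{Edges.} For $e=vw$, let $P_e$ be a polygon with the following sides. For each triangle $uvw$ there is a side identified with $I_u$. Its two neighbors, which meet it at $t_u=\pm1$, carry the labels $u^\pm$. Each of these triples of sides is followed by four further sides. If $e$ lies in no triangle, then $P_e$ has just four further sides. Each further side receives a new label, which we call \emph{private to $e$}.

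Choose a PL function $g_e\colon P_e\longrightarrow[-1,1]$ which equals $t_u$ on each side $I_u$, and put $h=g_e+t_v+t_w$ on $B_e$. For $\sigma=uvw$, the inclusion $I_u\subset P_e$ gives an inclusion $B_\sigma\subset B_e$ which respects $h$. Forgetting $t_v$ identifies $Z_e$ with
\begin{equation}\label{eq:slab}
\{(x,t_w)\in P_e\times I_w\ :\ |g_e(x)+t_w|\leq1\}.
\end{equation}
This is the region between two disjoint PL graphs over $P_e$. So $Z_e$ is a three-ball, and the $Z_\sigma$ with $\sigma\supset e$ are disjoint disks in its boundary. Likewise, the $D_\sigma$ are disjoint disks in $\partial D_e$.

Orient $D_e$ and $P_e$, and orient $Z_e$ by \eqref{eq:slab}. Reversing the direction in which $I_u$ is placed in $\partial P_e$ reverses the boundary orientation of $Z_\sigma$. We choose these directions, before choosing $g_e$, so that all the maps $D_\sigma\cong Z_\sigma$ preserve boundary orientations. By the disk theorem and coning, they extend to a PL homeomorphism $D_e\cong Z_e$.

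\smallskip
\emph{Vertices.} For a vertex $v$, take the prisms $P_{vw}\times I_w$, where $w$ is adjacent to $v$. For each triangle $uvw$, glue $P_{vw}\times I_w$ to $P_{vu}\times I_u$ along their common square $I_u\times I_w$. The result is a compact three-manifold $H_v$. The functions $g_{vw}+t_w$ agree on the squares and define a function $g_v$ on $H_v$. By \eqref{eq:slab}, our choices identify the three-manifold $\bigcup_{e\ni v}D_e\subset\partial D_v$ with
\[
H'_v=\{|g_v|\leq1\}\subset H_v.
\]
This inclusion is a homotopy equivalence, because it is one on each prism and on each square. Therefore
\[
P_v=D_v\cup_{H'_v\times\{0\}}\bigl(H_v\times[0,1]\bigr)
\]
is a compact contractible PL four-manifold. We regard $H_v$ as the submanifold $H_v\times\{1\}$ of $\partial P_v$. This gives inclusions $B_e\subset H_v\times I_v\subset B_v$ for all $e\ni v$.

Extend $g_v$ over $H_v\times[0,1]$ independently of the second coordinate, and then over $D_v$ as a PL function with values in $[-1,1]$. Put $h=g_v+t_v$ on $B_v$. Forgetting $t_v$ identifies $Z_v$ with $D_v\cup(H'_v\times[0,1])$. Absorbing this partial collar, we obtain a PL homeomorphism $D_v\cong Z_v$ which extends the maps $D_e\cong Z_e$.

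\smallskip
The chamber $C$ is obtained by gluing $B_v$ to $B_w$ along $B_{vw}$ for every edge $vw$. The blocks intersect in the same pattern as the dual cells. We have constructed a PL function $h$ on $C$ and an identification of $h^{-1}(0)$ with $Q$. From now on we regard $Q$, and hence $K$ and $V$, as subsets of $C$. The inclusion $K\subset C$ is a homotopy equivalence, because all the spaces $K\cap D_\rho$ and $B_\rho$ are contractible.

Orient $P_v$ by the ambient orientation of $D_v$, and give $B_v=P_v\times I_v$ the product orientation. For $e=vw$, the cells $D_v$ and $D_w$ induce opposite orientations on $D_e=Z_e$. Inside $B_e$, the positive $t_v$-direction and the positive $t_w$-direction both point to the side $h>0$ of $Z_e$. Hence $B_v$ and $B_w$ induce opposite orientations on $B_e$.

\subsection{The mirrors}

The mirrors of $P_e$ are its labeled sides, and $P_\sigma$ has no mirrors. To define those of $P_v$, we first tile the closed surface $\partial H_v$. In the prism $P_{vw}\times I_w$, give the faces $P_{vw}\times\{\pm1\}$ the labels $w^\pm$, and give the product of a labeled side with $I_w$ the label of that side. A \emph{tile} is the union of all faces in $\partial H_v$ with a given label.

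Every tile is a disk. Indeed, a tile with a private label is a rectangle, while the tile $w^\pm$ consists of $P_{vw}\times\{\pm1\}$ with one rectangle attached along each side $I_u$. The following is a complete list of the pairs of tiles that meet.
\begin{itemize}
\item[(a)] Each of the tiles $u^\pm$ meets each of the tiles $w^\pm$ if $uvw$ is a triangle.
\item[(b)] A tile whose label is private to $vw$ meets $w^+$, $w^-$, and the tiles labeled by the two neighboring sides of $P_{vw}$.
\end{itemize}
In each case the intersection is an arc. In (a) this arc consists of one edge of each of the two prisms, joined at a corner of the square $I_u\times I_w$.

The link of $v$ in $K$ has no cycle of length three. So three tiles which meet pairwise include one with a label private to some $vw$. By (b), they are then given by two consecutive labeled sides of $P_{vw}$ and one of $w^\pm$, and they have exactly one common point. No four tiles meet pairwise. Thus the tiling is dual to a flag triangulation $\Lambda_v$ of $\partial H_v$.

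Let $E_v$ be the closure of $\partial P_v\setminus H_v$. It is a compact three-manifold with boundary $\partial H_v$. Extend $\Lambda_v$ to a triangulation of $E_v$ (cf.~\cite{Armstrong}), and take the derived subdivision relative to $\Lambda_v$. A simplex of this subdivision is spanned by a possibly empty simplex of $\Lambda_v$ and the barycenters of a chain of simplices which contain it and are not in $\Lambda_v$. Since $\Lambda_v$ is flag, the subdivision is flag and contains $\Lambda_v$ as a full subcomplex. Give each interior vertex a new label, \emph{private to $v$}.

The mirrors of $P_v$ are the cells of $E_v$ dual to the vertices of this triangulation. Those which meet $H_v$ do so in the tiles. These mirrors, together with $H_v$, are the faces of a structure of PL manifold with corners on $P_v$.

Now give each block $B_\rho$ the product family of mirrors. For $v\in\rho$, the mirrors labeled $v^\pm$ are $\{t_v=\pm1\}$. The other mirrors are the preimages of the mirrors of $P_\rho$. By construction, for $\rho\subset\rho'$ each mirror of $B_\rho$ intersects $B_{\rho'}$ in the mirror with the same label, or in the empty set if there is none. Let $S$ be the set of all labels, and let $C_s$ be the union of the mirrors labeled $s$ in all blocks.

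\begin{lem}\label{l:flag}
The family $(C_s)_{s\in S}$ is flag.
\end{lem}

\begin{proof}
Let $L_\rho$ be the nerve of the mirrors of $B_\rho$. It is a join of flag complexes, hence flag. Every non-empty intersection of mirrors of $B_\rho$ is contractible. A label $v^\pm$ occurs in $L_\rho$ if and only if $\rho$ lies in the closed star of $v$. A label private to $\rho_0$ occurs in $L_\rho$ if and only if $\rho\subset\rho_0$.

Whether two labels are adjacent does not depend on the complex $L_\rho$ in which they both occur. For labels private to a vertex there is only one such complex. For the other labels the rules are as follows. Labels $u^\pm$ and $w^\pm$ are adjacent exactly when $uw$ is an edge of $K$. A label private to $e=vw$ is adjacent exactly to $v^\pm$, $w^\pm$ and the labels of the two neighboring sides of $P_e$. For $L_\sigma$ and $L_e$, these rules hold because $K$ has no four pairwise adjacent vertices. For $L_v$, they follow from (a) and (b), because $\Lambda_v$ is full and $K$ is flag.

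Let $J$ be a non-empty set of labels whose mirrors in $C$ meet pairwise. By the above, $C_J$ meets $B_\rho$ if and only if all labels in $J$ occur in $L_\rho$, and then $C_J\cap B_\rho$ is contractible. These simplices $\rho$ form a subcomplex $K_J$ of $K$, which is homotopy equivalent to $C_J$ by the nerve lemma.

If $J$ contains a label private to a vertex $v$, then all of $J$ occurs in $L_v$ and $K_J=\{v\}$. If it contains no such label, but does contain one private to an edge $e$, then all of $J$ occurs in $L_e$ and $K_J$ is the closed edge $e$. In the remaining case the labels in $J$ belong to pairwise adjacent vertices of $K$. Since $K$ is flag, these span a simplex whose closed star is $K_J$. In every case $K_J$ is contractible.
\end{proof}

\subsection{The level set}

\begin{proof}[Proof of Theorem~\ref{t:construction}]
Put $U=U(C,S)$, let $\pi\colon U\longrightarrow C$ be the projection, and let $U_\rho=\pi^{-1}(B_\rho)$. Write $\T=\R/8\Z$. The reflections $t\mapsto\pm2-t$ of $\T$ commute, and they identify $\T$ with $U(I_v,\{v^+,v^-\})$. Since the mirrors of a block form a product family, we have
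\begin{equation}\label{eq:product}
U_\rho=N_\rho\times\prod_{v\in\rho}\T.
\end{equation}
Here $N_\rho$ is obtained by reflecting $P_\rho$, using all labels other than $v^\pm$ for $v\in\rho$. It is a compact PL manifold, possibly disconnected. Its boundary comes from the faces of $P_\rho$ which are not mirrors, namely from $H_v$ if $\rho=v$, and from the sides $I_u$ if $\rho$ is an edge. Hence
\begin{equation}\label{eq:boundary}
\dim U_\rho=5-\dim\rho,\qquad\partial U_\rho=\bigcup_{\rho'\supsetneq\rho}U_{\rho'}.
\end{equation}

It follows that $U$ is a closed PL five-manifold. Indeed, the link of an interior point of $U_e$ consists of two balls glued along their boundaries. The link of a point of $U_\sigma$ consists of three balls, each bounded by two of three balls of one dimension less with a common boundary sphere. By coning, this is the join of that sphere with a circle. The manifold $U$ is connected. It is also orientable, since the blocks $\gamma B_v$, with orientations multiplied by the parity of $\gamma$, add up to a cycle.

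\smallskip
\emph{A circle-valued map.} Call a map defined on $C$ \emph{invariant} if, for every $v$, its restriction to $B_v$ does not depend on $t_v$. There is an invariant PL map $q\colon C\longrightarrow K$ with $q(B_\rho)\subset K\cap D_\rho$ for all $\rho$. To obtain it, send each $B_\sigma$ to the barycenter of $\sigma$, and extend first over the $P_e$ and then over the $P_v$, using that $K\cap D_\rho$ is contractible. For the same reason, $q|_K$ is homotopic to the identity.

Choose a PL map $\chi\colon K\longrightarrow\T$ which classifies the covering $\wh K$, with $\delta$ corresponding to the positive generator. The covering is trivial over $K\cap V\simeq K_0$, so we may assume that $\chi$ vanishes there. Then $\chi\circ q$ is invariant and vanishes on $V$.

Next, for every vertex $v$ we choose a PL function $\lambda_v\colon C\longrightarrow[-1,1]$ such that
\begin{itemize}
\item $\lambda_v=t_v$ on $B_v$, and $\lambda_v=\pm1$ on $C_{v^\pm}$;
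\item for $w\neq v$, the restriction of $\lambda_v$ to $B_w$ does not depend on $t_w$.
\end{itemize}
For this we must give compatible functions on the $P_\rho$ with $v\notin\rho$. On $P_\sigma$ take the value $0$. On $P_e$ prescribe $t_v$ on the side $I_v$ and $\pm1$ on the sides $v^\pm$, if these occur, and $0$ on the other sides $I_u$; then extend. On $P_w$ the function is now prescribed on $H_w$. It equals $\pm1$ on the tiles $v^\pm$, if these occur. Extend it by $\pm1$ over the two disjoint mirrors $v^\pm$, and then over $P_w$.

Let $v^\pm$ act on $\T$ by $t\mapsto\pm2-t$, and let the other generators of $W_S$ act trivially. With this action, $\theta_v[\gamma,x]=\gamma\cdot\lambda_v(x)$ defines a PL map $\theta_v\colon U\longrightarrow\T$. We put
\[
\psi=\sum_v\theta_v+\Bigl(h-\sum_v\lambda_v+\chi\circ q\Bigr)\circ\pi\ \colon\ U\longrightarrow\T.
\]
The map in parentheses is invariant. On $U_v=N_v\times\T$, the map $\theta_v$ is the second projection, and every $\theta_w$ with $w\neq v$ factors through the first. Thus $\psi$ commutes with the rotation of each circle factor in \eqref{eq:product}. In other words,
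\begin{equation}\label{eq:linear}
\psi\bigl(x,(z_v)_{v\in\rho}\bigr)=\psi_\rho(x)+\sum_{v\in\rho}z_v\quad\text{on }U_\rho,
\end{equation}
for some PL map $\psi_\rho\colon N_\rho\longrightarrow\T$. On the chamber $C$ we have $\psi=h+\chi\circ q$. On every chamber $\psi$ is homotopic to $\chi\circ q$, since the other summands lift to $\R$ there.

\smallskip
\emph{The manifold $F$.} Let $F=\psi^{-1}(0)$ and $F_\rho=F\cap U_\rho$. Since $h$ and $\chi\circ q$ vanish on $V$, we have $V\subset F$. By \eqref{eq:linear}, forgetting one circle coordinate gives a PL homeomorphism $F_\rho\cong N_\rho\times\T^{\dim\rho}$. So the $F_\rho$ satisfy \eqref{eq:boundary} with all dimensions lowered by one. The argument given for $U$ shows that $F$ is a closed PL four-manifold.

Consider the infinite cyclic covering
\[
\wh U=\{(x,t)\in U\times\R\ :\ \psi(x)=t\bmod8\}.
\]
Its restriction to $K$ is $\wh K$. In particular, $\wh U$ is connected and $\delta$ extends to it. Identify $F$ with $F\times\{0\}$. By \eqref{eq:linear}, rotating one circle factor identifies the preimage of $U_\rho$ with $F_\rho\times\R$. By the gluing principle, $F\subset\wh U$ is a homotopy equivalence. In particular, $F$ is connected. The Wang sequence
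\[
0=H_5(\wh U)\longrightarrow H_5(U)\longrightarrow H_4(\wh U)\xrightarrow{\ \delta_*-1\ }H_4(\wh U)
\]
and $H_5(U)=\Z$ show that $F$ is orientable and that $\delta$ acts trivially on $H_4(\wh U)$.

Let $r\colon\wh U\longrightarrow F$ be a deformation retraction, and put $\tau=r\circ\delta|_F$ and $i=r|_{\wh K}$. Then $\tau$ is a homotopy equivalence of degree one, and (1) holds. Property (2) holds for the lift $K_0\times\{0\}$.

Finally, let $A$ be as in (3). The preimage $\wh C$ of $C$ deformation retracts onto $\wh K$, so $C^+=\wh C\cup_{\wh K}A$ deformation retracts onto $A$. The map $r$ induces a homotopy equivalence
\[
\wh U\cup_{\wh C}C^+=\wh U\cup_{\wh K}A\longrightarrow F\cup_iA.
\]
The chamber $C\simeq K$ is aspherical, and the preimage of every chamber is homotopy equivalent to $\wh K$. Hence (3) and (4) follow from Lemmas~\ref{l:reflection} and~\ref{l:flag}.
\end{proof}

\section{Self-maps of degree one}\label{s:self}

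We now apply Theorem~\ref{t:construction} to prove Theorem~\ref{t:main}. We first describe the two-complexes to be used, and then a suitable thickening.

A \emph{relay} is a finite connected aspherical two-complex with two loops of infinite order, its \emph{input} and \emph{output}, such that attaching a two-cell along the input gives a contractible complex. The \emph{chain} of a sequence of relays $Y_k$ is obtained by joining the output of each $Y_k$ to the input of $Y_{k+1}$ with an annulus. A chain is a graph of aspherical spaces with $\pi_1$-injective edge spaces. It is therefore aspherical, and each $Y_k$ is $\pi_1$-injective in it.

\begin{lem}\label{l:chain}
Let $A_0$ be a connected CW complex. Let $A$ be obtained from $A_0$ and a chain of relays $Y_1,Y_2,\dots$ by joining a null-homotopic loop in $A_0$ to the input of $Y_1$ with an annulus. Then $A_0\subset A$ is a homotopy equivalence.
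\end{lem}

\begin{proof}
Let $A_k$ be the part of $A$ ending with $Y_k$. Since the loop is null-homotopic, $A_1$ is homotopy equivalent, relative to $A_0$, to $A_0\vee(Y_1\cup D^2)$, where $D^2$ is attached along the input. The second summand is contractible. So $A_0\subset A_1$ is a homotopy equivalence, and the output of $Y_1$ is null-homotopic in $A_1$. By induction all inclusions $A_k\subset A_{k+1}$ are homotopy equivalences, and the lemma follows.
\end{proof}

Our basic relay is the presentation complex $Y$ of Baumslag's group
\begin{equation}\label{eq:G}
G=\langle a,b\mid dad^{-1}a^{-2}\rangle,\qquad\text{where }d=bab^{-1},
\end{equation}
with input $b$ and output $a$. This group is obtained from $\langle a\rangle\cong\Z$ by two HNN extensions along infinite cyclic subgroups, with stable letters $d$ and $b$. Correspondingly, $Y$ is homotopy equivalent to a circle with two annuli attached in succession. Hence $Y$ is aspherical, and $a$ and $b$ have infinite order. Setting $b=1$ turns the relator into $a^{-1}$. So attaching a two-cell along $b$ gives a simply connected two-complex of Euler characteristic one, which is contractible. On the other hand, setting $a=1$ gives the infinite cyclic group generated by $b$.

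The next lemma realizes the latter quotient by a collapsing map between four-manifolds.

\begin{lem}\label{l:V}
There are compact, oriented, smooth four-manifolds $V$ and $V^+$ with the same connected boundary, and a map $p\colon V\longrightarrow V^+$ which is the identity on the boundary, such that
\begin{enumerate}
\item $V$ consists of a $0$-handle, two $1$-handles and a $2$-handle, which realize the presentation \eqref{eq:G};
\item $V^+$ is homotopy equivalent to a circle, $p_*(a)=1$, and $p_*(b)$ generates $\pi_1(V^+)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the split union in $S^3$ of a Hopf link $\alpha\cup\eta_0$ and an unknot $\beta$. Choose a base point on $\eta_0$. The fundamental group of the complement of $\alpha\cup\beta$ is free on meridians $a$ and $b$, chosen so that $\eta_0$ represents $a^{-1}$. The elements $a$ and $d=bab^{-1}$ are both meridians of $\alpha$. Pull two short arcs of $\alpha$ towards the base point along the corresponding paths. We obtain a cylinder $D^2\times[0,1]$ which meets the link in three vertical strands. One belongs to $\eta_0$ and starts at the base point. The other two belong to $\alpha$ and have meridians $a$ and $d$.

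Replace the strand of $\eta_0$ by one which travels around the other two along the commutator $dad^{-1}a^{-1}$. This inserts a Borromean braid into the cylinder. Call the new component $\eta$. The link $\alpha\cup\beta$ is still trivial, and $\eta$ represents $dad^{-1}a^{-2}$ in its complement.

The inserted braid becomes trivial when either strand of $\alpha$ is deleted. We can therefore isotope it, relative to its ends, so that the strand of $\eta$ and one strand of $\alpha$ are vertical. The remaining strand has winding number zero around the strand of $\eta$, so it is homotopic to a vertical strand in the complement of the latter. This second picture shows that $\eta\cup\beta$ is a trivial link, and that $\alpha$ is homotopic in its complement to a meridian of $\eta$.

In the notation of Kirby diagrams~\cite[Section 5.4]{GS}, let $V$ be given by dots on $\alpha$ and $\beta$ and framing zero on $\eta$. Let $V^+$ be given by dots on $\eta$ and $\beta$ and framing zero on $\alpha$. Both boundaries are the result of zero-surgery on $\alpha\cup\beta\cup\eta$. The first picture gives (1). The second shows that $V^+$ is homotopy equivalent to a circle, represented by the meridian of $\beta$.

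The only non-zero linking number is that of $\alpha$ and $\eta$, which is $\pm1$. Thus $H_1(\partial V)$ is generated by the meridian of $\beta$. Choose a map $V\longrightarrow V^+$ which kills $a$ and sends $b$ to this meridian. On $H_1(\partial V)$ it agrees with the inclusion of the boundary of $V^+$. Since $V^+\simeq S^1$, its restriction to $\partial V$ is homotopic to that inclusion. The homotopy extension property gives $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
It suffices to treat $n=4$, since we can then multiply by the identity of a torus.

Attach to the manifold $V$ of Lemma~\ref{l:V} an oriented $1$-handle and a $2$-handle, so that the new generator conjugates $a$ to $b$. The cores of all the handles, extended radially to the cores of lower index, form a two-dimensional spine $K$. Those of $V$ form a subpolyhedron $K_0\simeq Y$ with regular neighborhood $V$. Up to homotopy equivalence relative to $K_0$, the space $K$ is $Y$ with an annulus joining $a$ to $b$. So $K$ is aspherical. It has an infinite cyclic covering $\wh K$ which we may identify, up to homotopy, with the chain of copies $Y_k$ of $Y$, $k\in\Z$, where $\delta(Y_k)=Y_{k+1}$. Let $a_k$ be the output of $Y_k$.

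Let $F$, $\tau$ and $i$ be given by Theorem~\ref{t:construction}, and number the copies so that the lift in (2) is $Y_0$. Define
\[
M=(F\setminus\inter V)\cup_\partial V^+,\qquad j=\mathrm{id}\cup p\colon F\longrightarrow M.
\]
Then $M$ is a closed, connected, oriented PL four-manifold, hence smoothable, and $j$ has degree one.

We first show that $M$ is aspherical. Let $A$ be the union of $\wh K$ with the mapping cylinder of $p|_{Y_0}\colon Y_0\longrightarrow V^+$. By (2), $F\cup_iA$ is the union of $F$ with the mapping cylinder of $p|_{K_0}$. Since $V$ deformation retracts onto $K_0$, the map $j$ extends to a homotopy equivalence $F\cup_iA\longrightarrow M$.

Let $A_0\subset A$ consist of the chain of the $Y_k$ with $k\leq0$, together with the mapping cylinder. The loop $a_0$ is null-homotopic in $A_0$, so $A_0\simeq A$ by Lemma~\ref{l:chain}. The input of $Y_0$ is a homotopy equivalence from the circle to the mapping cylinder. Hence $A$ deformation retracts onto the chain of the $Y_k$ with $k\leq-1$. In particular, $A$ is aspherical and $a_{-1}$ is non-trivial in $\pi_1(A)$. By (3), $M$ is aspherical and $j\circ i(a_{-1})$ is non-trivial in $\pi_1(M)$.

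Let $R_k$ be the normal closure of $i(a_k)$ in $\pi_1(F)$. By van Kampen's theorem, $j$ identifies $\pi_1(M)$ with $\pi_1(F)/R_0$. The loop $a_k$ is freely homotopic to the input of $Y_{k+1}$, which normally generates $\pi_1(Y_{k+1})$. Together with (1), this gives
\[
\tau_*(R_k)=R_{k+1}\subset R_k.
\]
So $\tau_*$ induces an endomorphism of $\pi_1(M)$. Since $M$ is aspherical, it is realized by a map $f\colon M\longrightarrow M$ with $f\circ j\simeq j\circ\tau$. Both $j$ and $\tau$ have degree one, and therefore so does $f$. The kernel of $f_*$ is $R_{-1}/R_0$, which we have just seen to be non-trivial.
\end{proof}

\section{Mutual domination}\label{s:order}

To prove Theorem~\ref{t:order}, we alternate $Y$ with a second relay and cut the chain at two different places. We shall distinguish the resulting groups by the following condition on a torsion-free group, where $\nu_3$ denotes the $3$-adic valuation:
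\begin{equation}\tag{$*$}
\text{if $x\neq1$, $ml\neq0$ and $x^m$ is conjugate to $x^l$, then $\nu_3(m)=\nu_3(l)$.}
\end{equation}
This condition passes to subgroups and to direct products.

\begin{lem}\label{l:star}
Condition $(*)$ holds for
\begin{enumerate}
\item the group $\langle a,d\mid dad^{-1}=a^2\rangle$;
\item the fundamental group of a tree of groups with infinite cyclic edge groups, if the vertex groups satisfy $(*)$;
\item an HNN extension of a group satisfying $(*)$ along two infinite cyclic subgroups, if no non-trivial element of one is conjugate in the base group to an element of the other.
\end{enumerate}
\end{lem}

\begin{proof}
A torsion-free group satisfies $(*)$ if and only if there is a conjugation invariant, integer-valued function $\nu$ on its non-trivial elements with $\nu(x^m)=\nu(x)+\nu_3(m)$. Indeed, call two elements equivalent if they have conjugate non-trivial powers, and choose a representative $x_0$ of each class. If $(*)$ holds, then $\nu(x)=\nu_3(l)-\nu_3(m)$, for $x^m$ conjugate to $x_0^l$, is well defined. The converse is clear. We may change $\nu$ by a constant on each class.

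Each group in the lemma is the fundamental group of a graph of groups, and we can choose such functions on the vertex groups so that they agree on the edge groups. In (1) take $\nu(a^m)=\nu_3(m)$. In (2) adjust the constants one vertex at a time, and in (3) adjust the constant on one class. Fixed sets in the Bass--Serre tree are connected, so these functions combine to such a function on all non-trivial elliptic elements. This proves $(*)$ for elliptic $x$. For hyperbolic $x$, translation lengths give $|m|=|l|$.
\end{proof}

Define
\[
G^*=\langle G,c,z\mid cb^2c^{-1}=ab^3,\ zbz^{-1}=c\rangle.
\]
This group arises from $G$ by two HNN extensions along infinite cyclic subgroups. So the complex $Y^*\supset Y$ obtained by adding these generators and relations is aspherical, and $z$ and $a$ have infinite order. Setting $z=1$ gives $c=b$, then $a=b^{-1}$, then $d=a$, and finally $a=1$. Since $Y^*$ has Euler characteristic zero, it is a relay with input $z$ and output $a$.

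\begin{lem}\label{l:Gstar}
The groups $G$ and $G^*$ satisfy $(*)$.
\end{lem}

\begin{proof}
We start with Lemma~\ref{l:star}(1) and apply part (3) to the extensions with stable letters $b$, $c$ and $z$. For the first and the last, the hypothesis follows from the exponent sums in $d$ and in $c$ respectively.

It remains to show that $b$ and $ab^3$ have no conjugate non-trivial powers in $G$. Otherwise the exponent sum in $b$ shows that $(ab^3)^k$ is conjugate to $b^{3k}$ for some $k\geq1$. Both words are cyclically reduced in the HNN extension $G$, in which $b^{-1}db=a$. Collins's conjugacy lemma~\cite[Theorem IV.2.5]{LS} gives $(ab^3)^k=a^mb^{3k}a^{-m}$ for some $m$, that is,
\[
b^{-3k}a^{1-m}b^3(ab^3)^{k-1}a^m=1.
\]
Since $\langle a\rangle\cap\langle d\rangle$ is trivial, Britton's lemma forces $m=1$. The remaining word $b^{-3(k-1)}(ab^3)^{k-1}a$ is reduced and non-trivial, which is a contradiction.
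\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:order}]
Let first $n=4$. Take disjoint copies of $Y$ and $Y^*$, and join the output of each to the input of the other with an annulus. The resulting complex is aspherical and contains two disjoint copies of $Y$, one of them inside $Y^*$. As in Section~\ref{s:self}, we realize it up to homotopy as the spine $K$ of an oriented handlebody, obtained by attaching $1$- and $2$-handles to two copies of $V$. Let $K_0$ be the union of their spines.

Let $\wh K$ be the covering given by the chain $(Y_k)_{k\in\Z}$, where $Y_k$ is a copy of $Y$ for even $k$ and of $Y^*$ for odd $k$, and $\delta(Y_k)=Y_{k+2}$. Theorem~\ref{t:construction} gives a manifold $F$ containing two disjoint copies of $V$. The first corresponds to some $Y_{k_1}$ with $k_1$ even. The second corresponds to the copy of $Y$ in some $Y_{k_2}$ with $k_2$ odd. Let $M_1$, resp.\ $M_2$, be obtained by replacing the first, resp.\ second, copy by $V^+$. As before, we have collapsing maps $j_1\colon F\longrightarrow M_1$ and $j_2\colon F\longrightarrow M_2$ of degree one. Each of the two manifolds is homotopy equivalent to $F\cup_iA$, where $A$ is $\wh K$ with the corresponding mapping cylinder attached.

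For $M_1$, the argument of Section~\ref{s:self} shows that $A$ deformation retracts onto the chain of the $Y_k$ with $k<k_1$. So $M_1$ is aspherical. The groups $\pi_1(A)$ and $\pi_1(\wh K)$ satisfy $(*)$, by Lemmas~\ref{l:star}(2) and~\ref{l:Gstar}. By Theorem~\ref{t:construction}(4), so does the torsion-free group $\pi_1(M_1)$.

For $M_2$, attaching the mapping cylinder to $Y\subset Y^*$ replaces $Y$ by the circle $b$, up to homotopy. The result is the presentation complex of
\[
\langle b,c,z\mid cb^2c^{-1}=b^3,\ zbz^{-1}=c\rangle.
\]
This group again arises from $\Z$ by two HNN extensions. So the complex is aspherical, and $b$ and the input $z$ have infinite order. By Lemma~\ref{l:chain}, $A$ is homotopy equivalent to this complex joined along $z$ to the chain of the $Y_k$ with $k<k_2$. Hence $A$ is aspherical. By Theorem~\ref{t:construction}(3), $M_2$ is aspherical and $\pi_1(M_2)$ contains elements $b\neq1$ and $c$ with $cb^2c^{-1}=b^3$.

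A finite index subgroup of $\pi_1(M_2)$ contains $b^k$ and $c^k$ for some $k\geq1$, and $c^k$ conjugates $(b^k)^{2^k}$ to $(b^k)^{3^k}$. Such a subgroup violates $(*)$, so it does not embed in $\pi_1(M_1)$.

Let $R_k\subset\pi_1(F)$ be the normal closure of the image of the output of $Y_k$. Then
\[
\pi_1(M_1)=\pi_1(F)/R_{k_1},\qquad\pi_1(M_2)=\pi_1(F)/R_{k_2},\qquad R_{k+1}\subset R_k,\qquad\tau_*(R_k)=R_{k+2}.
\]
For large $m$ we have $\tau^m_*(R_{k_1})\subset R_{k_2}$. Since $M_2$ is aspherical, there is a map $f\colon M_1\longrightarrow M_2$ with $f\circ j_1\simeq j_2\circ\tau^m$, and it has degree one. A map in the other direction is obtained in the same way.

For $n>4$, multiply both manifolds by $T^{n-4}$. The first fundamental group still satisfies $(*)$, and the second still contains $b$ and $c$.
\end{proof}

\section{A further application and final remarks}\label{s:final}

\subsection{Other degrees}

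The strong version of Hopf's problem cannot be repaired by excluding degrees $\pm1$.

\begin{cor}
For every $n\geq5$ there is a closed, oriented, smooth, aspherical $n$-manifold which admits, for every integer $k\neq0$, a self-map of degree $k$ that is not $\pi_1$-injective. None of these maps is a homotopy equivalence or homotopic to a covering.
\end{cor}

\begin{proof}
Let $f\colon M\longrightarrow M$ be the four-dimensional example of Theorem~\ref{t:main}. Take its product with a self-map of degree $k$ of $T^{n-4}$.
\end{proof}

\subsection{Two questions}

The maps in the corollary are not $\pi_1$-surjective when $|k|>1$. Does some closed oriented aspherical manifold admit a $\pi_1$-surjective self-map of degree greater than one?

The fundamental groups of all our examples contain a non-trivial element which is conjugate to its square, so these manifolds carry no metric of non-positive curvature. Is the fundamental group of every closed non-positively curved manifold Hopfian?

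\end{document}
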